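# Sampling from polytopes and estimating their volume in subcubic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** The volume of a polytope is usually estimated by running a random walk inside it. The running time depends on the cost of recovering from a cold start, on the number of steps, and on the arithmetic in each step. For a polytope in $\mathbb R^n$ with $O(n)$ facets, the published bounds that we know of are of order $n^4$ or more.

We estimate the volume of a polytope given by $m$ inequalities, to relative error $\epsilon$, in $\tilde O(m^{(3+\omega)/2}/\epsilon^2)$ operations on real numbers. Here $\omega$ is the matrix multiplication exponent, so the exponent of $m$ is at most $2.686$. No warm start or rounding is assumed. After preprocessing of the same order, approximately uniform and nearly uncorrelated samples cost $\tilde O(m^{1.686})$ operations each, amortized. For $m=O(n)$, this is less than the cost of multiplying the constraint matrix by one vector.

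The algorithm uses a billiard walk with randomized reflections. We prove that this walk contracts relative entropy at a dimension-free rate from any start. We then show how to center a polytope with polylogarithmically many runs of the walk, and how to simulate many walks together without visiting distant facets.

## 1 Introduction

Drawing an approximately uniform point from a polytope
$$P=\{x\in\mathbb R^n:\langle a_i,x\rangle\le b_i,\ 1\le i\le m\}$$
is the basic step in estimating its volume. It is also the form in which the sampling problem for convex bodies arises in applications such as metabolic networks. We assume that the inequalities are given, along with a point $x_{\rm in}$ and radii $r,R$ such that $B(x_{\rm in},r)\subseteq P\subseteq B(x_{\rm in},R)$. The case of main interest is $m=O(n)$.

Dyer, Frieze and Kannan [DFK91] gave the first polynomial time algorithm, using only a membership oracle. In that model, $\tilde O(n^3/\epsilon^2)$ queries are now known to suffice, by the Gaussian cooling of Cousins and Vempala [CV18] and the rounding algorithm of Liu, Peng, Stepin and Tang [LPST26]. A query to a polytope takes $O(mn)$ operations, however. Algorithms tailored to polytopes take time $\tilde O(m^2n^{\omega-1/3}/\epsilon^2)$ [LV18] and $\tilde O(mn^{c+1/2}+mn^c/\epsilon^2)$ with $c<3.2$ [JLLV26].

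The cost of a step is also a main reason for studying coordinate hit-and-run. Narayanan, Rajaraman and Srivastava [NRS22] proved that this walk mixes in polynomial time from a cold start, and Kook and Vempala [KV26] improved their bound substantially. Two open problems in [NRS22] concern implementation: whether a walk can save time by ignoring distant facets, and whether a body can be rounded in a way that keeps steps cheap. We take up the question behind both, which is how small the total running time can be.

Existing methods meet a natural obstacle at $n^3$. A volume estimate uses about $n$ samples. Even an ideal trajectory meets about $n$ facets between samples, and each such collision changes the rate at which it approaches every other facet.

### 1.1 Contributions

Fix $\omega\in(2,3]$ such that $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations. One may take $\omega=2.372$ [ADV+25]. We count operations on real numbers, as specified in Section 2.1. The notation $\tilde O$ hides powers of logarithms of the parameters, including $R/r$. We write $\mu$ for the uniform distribution on $P$.

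**Theorem 1.1 (see Section 6).** *There is a randomized algorithm that, given $P$ and $\epsilon\in(0,1/2)$, uses $\tilde O(m^{(3+\omega)/2}/\epsilon^2)$ operations in expectation and outputs $\hat v$ such that $|\log(\hat v/\operatorname{vol}P)|\le\epsilon$ with probability at least $2/3$.*

To our knowledge, this is the first subcubic bound. For $m=O(n)$ and fixed $\epsilon$, it is asymptotically less than the cost of finding the volume of a parallelepiped by Gaussian elimination.

**Theorem 1.2 (see Section 7).** *Given $P$, $k$ and $\eta\in(0,1/2)$, one can generate points $Y_1,\dots,Y_k$ in*
$$\tilde O\big(m^{(3+\omega)/2}+k\,m^{(1+\omega)/2}\big)$$
*expected operations such that, for every $l$ and all measurable sets $E,F$,*
$$\big|\Pr[Y_l\in E,\ (Y_j)_{j\ne l}\in F]-\mu(E)\Pr[(Y_j)_{j\ne l}\in F]\big|\le\eta .$$
*Moreover, in $\tilde O(m^{(3+\omega)/2})$ expected operations one can find, with probability $1-\eta$, an affine map under which $\mu$ has mean of norm at most $1/2$ and covariance between $I/2$ and $2I$.*

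Thus each $Y_l$ is nearly uniform and nearly uncorrelated with the rest. We do not claim that the joint law is close to $\mu^{\otimes k}$ in total variation.

Both algorithms sample from the truncated Gaussians
$$\mu_{\lambda,y}(x)\propto e^{-\lambda^2|x-y|^2/2}\,\mathbf 1_P(x).$$
Our walk $\mathcal W_{\lambda,y}$ draws a Gaussian velocity and follows harmonic motion about $y$ for a random time of order $1/\lambda$. At each facet it rebounds with a fresh normal speed. Let $D$ denote relative entropy.

**Theorem 1.3 (see Section 4.1).** *For all $P,\lambda,y$ and every distribution $\nu$ with $D(\nu\|\mu_{\lambda,y})<\infty$,*
$$D(\nu\mathcal W_{\lambda,y}\,\|\,\mu_{\lambda,y})\le\tfrac45\,D(\nu\,\|\,\mu_{\lambda,y}).$$

In particular, a cold start, with density $\exp(\mathrm{poly}(n))$, is forgotten in $O(\log n)$ steps.

### 1.2 Discussion

Billiard walks were proposed for sampling by Gryazina and Polyak [GP14], and harmonic motion for truncated Gaussians by Pakman and Paninski [PP14]. Chalkis et al. [CFTZ21] process a collision in $O(m)$ time by storing the Gram matrix of the normals. Eberle and Lörler [EL26] proved $L^2$ rates for reflected kinetic processes, which [LPST26] use from a warm start. For recent barrier-based samplers, see [GSTY26].

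The proof of Theorem 1.3 pairs the velocity with an optimal transport displacement. This idea is due to Lu [Lu26], for underdamped Langevin dynamics, and was used for Hamiltonian Monte Carlo by Monmarché and Wang [MW26]. We observe that every inward kick at a wall has a favourable sign in this argument. We also average over time, which removes the need for regularity estimates.

Lists of nearby obstacles go back to Verlet [Ver67]. Mangoubi and Vishnoi [MV19] skip distant facets in the ball walk, and [JLLV26] batch its constraint evaluations by fast matrix multiplication. We combine the two devices across different walkers. Our cooling path joins Gaussian cooling [CV18] with the noisy centers of stochastic localization [Eld13]. Doubling the sample size while improving the rounding follows [JLLV26].

The oracle lower bounds of [RV08, LPST26] do not apply here, since we read the inequalities.

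### 1.3 Technical overview

**Cold starts.** Entropy contraction bounds the number of steps, but a step could contain many grazing collisions. Randomizing the outgoing normal speed prevents this. Each collision then transfers a constant expected momentum, and the total transfer is bounded by differentiating $\langle v,x\rangle$.

**Finding a center.** We need a point whose slacks are comparable to the mean slacks under $\mu$. Consider the ratios of the mean slacks to the current ones. The analytic center bounds their $\ell_1$ norm by $O(m)$. We sample a Gaussian of width $O(\sqrt m)$ in the local metric, and an entropy inequality shows that recentering halves their $\ell_\infty$ norm.

**Many walks at once.** In equilibrium, a walker has about $\tau m$ facets within reach over a time $\tau$, and hits about $\tau m$ of them. We simulate each time block using only those facets, and then update all $m$ walkers by matrix multiplication. The cost per unit time is about $\tau m^3+m^\omega/\tau$. Balancing the terms gives $m^{(3+\omega)/2}$.

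**Cooling in parallel.** Batching needs many walkers in equilibrium at once, whereas cooling is normally sequential. We center the Gaussians at noisy copies of one uniform point. That point is then an equilibrium start at every temperature.

### 1.4 Open problems

The natural target is $m^{\omega+o(1)}$, since estimating a determinant is a special case. Our bound depends only on $m$, and one would like near-linear dependence on $m$ when $m\gg n$. We do not analyze rounding errors, so a bit complexity bound remains to be proved. Finally, we do not know whether fully independent samples can be produced at the amortized cost of Theorem 1.2.

## 2 Preliminaries

### 2.1 Computational model

Arithmetic, comparisons, elementary functions of a real number, and drawing a uniform or Gaussian variable each cost one operation. For $k\le m$, multiplying an $m\times m$ matrix by an $m\times k$ matrix, or an $m\times k$ matrix by a $k\times m$ matrix, costs $O(m^2k^{\omega-2})$. Inversion and Cholesky factorization cost $O(m^\omega)$ [BH74].

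A procedure implements an ideal experiment *with error $\eta$ at cost $T$* if the two can be coupled so that they agree on an event $\mathcal E$ of probability at least $1-\eta$, and $\mathbb E[\text{operations}\cdot\mathbf 1_{\mathcal E}]\le T$. Errors and costs add under composition. Aborting after $T/\eta$ operations gives expected running time at most $2T$ and error at most $2\eta$.

Throughout, $L$ is a sufficiently large constant times $\log(m/\eta)$. We may assume that $1/\eta$ exceeds the other parameters in use, namely $k$, $1/\epsilon$ and $\lambda^{\pm1}$.

### 2.2 Geometric and probabilistic facts

Let $s_i(x)=b_i-\langle a_i,x\rangle$ and $\bar s_i=\mathbb E_\mu s_i$. Let $A$ have rows $a_i$, and put $G=AA^{\mathsf T}$. We call $P$ *normalized* if $b_i=1$ and $|a_i|\le1$ for all $i$. We call it *balanced* if in addition $1/2\le\bar s_i\le2$ for all $i$.

To pass to *Dikin coordinates* at an interior point $z$, move $z$ to the origin, divide the $i$th inequality by $s_i(z)$, and change basis so that $\sum_i a_ia_i^{\mathsf T}=I$. Then $P$ is normalized and
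$$|x|^2=\sum_i(1-s_i(x))^2.\tag{1}$$
This costs $O(m^\omega)$, including the computation of $G$ and of the Jacobian.

Slacks are log-concave under $\mu$ and under $\mu_{\lambda,y}$, so the following applies to them.

**Lemma 2.1.** *Let $S\ge0$ have a log-concave density and mean $\bar S$.*

1. *$\mathbb ES^j\le j!\,\bar S^j$ for every $j$. In particular, $\mathbb Ee^{S/2\bar S}\le2$.*
2. *$\Pr[S\le u]\le21u/\bar S$ for all $u\ge0$.*
3. *The average of $L$ independent copies of $S$ lies in $[\bar S/2,2\bar S]$, except with probability $2e^{-\Omega(L)}$.*

Item 1 is classical [KPB61], and item 3 follows from it by Bernstein's inequality. Item 2 is proved in Appendix A.1.

Let $\gamma$ be the standard Gaussian measure. We use the entropy inequality
$$\mathbb E_\nu f\le D(\nu\|\rho)+\log\mathbb E_\rho e^f.\tag{2}$$
If $B(x,\zeta)\subseteq P$ and $\nu$ is uniform on this ball, then
$$D(\nu\|\mu_{\lambda,y})\le\tfrac12\lambda^2(|x-y|+\zeta)^2+n\log\frac{2\sqrt n}{\lambda\zeta}.\tag{3}$$
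Indeed, the normalizing constant of $\mu_{\lambda,y}$ is at most $(2\pi/\lambda^2)^{n/2}$, and the ball has volume at least $(2\zeta/\sqrt n)^n$.

A pair $(X,y)$ is *planted at $\lambda$* if $X\sim\mu$ and $y=X+g/\lambda$, with $g\sim\gamma$ independent of $X$. By Bayes' rule, the law of $X$ given $y$ is then $\mu_{\lambda,y}$.

## 3 A billiard walk for truncated Gaussians

A *trajectory* $(x_t,v_t)$ obeys $\dot x=v$ and $\dot v=-\lambda^2(x-y)$ inside $P$. On reaching a facet with outward unit normal $\mathbf n$, it has a *collision*. The component $\langle v,\mathbf n\rangle$ is replaced by $-\xi$, where $\xi$ is a fresh variable with the Rayleigh density $\xi e^{-\xi^2/2}$ on $(0,\infty)$. The other components are unchanged.

One step of $\mathcal W_{\lambda,y}$ from $x$ is as follows. Draw $v\sim\gamma$, and draw $u\in[0,1]$ with density $30u^2(1-u)^2$ (the median of five uniform variables). Follow the trajectory from $(x,v)$ for time $10u/\lambda$, and return the position.

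**Lemma 3.1.** *Started from $\Pi=\mu_{\lambda,y}\otimes\gamma$, the trajectory is almost surely defined for all time, has finitely many collisions in bounded intervals, and has law $\Pi$ at every time. For $f\ge0$, the expected sum of $f$ over the collision points in a time interval of length $\tau$ is at most $\tau\int_{\partial P}f\,\mu_{\lambda,y}\,dS$.*

*Proof.* Free flight preserves phase space volume and the density $\rho$ of $\Pi$. Flights that meet a ridge or touch a facet tangentially form a null set, because such states have codimension two. Put $F^\pm=\langle v,\mathbf n\rangle_\pm\,\rho\,dS\,dv$ and fix a horizon $T$.

Define the *source measure* to be $\Pi$ at time $0$ together with $dt\otimes F^-$ on $[0,T]$. Define the *sink measure* to be $\Pi$ at time $T$ together with $dt\otimes F^+$. By Liouville's theorem, flying until the next collision or until time $T$ carries the source measure to the sink measure. Under $F^+$ the normal speed is Rayleigh and independent of the other variables, so a collision carries $F^+$ to $F^-$.

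By induction on $N$, the expected counting measure of the initial states of the first $N$ flights is dominated by the source measure. That of their final states is therefore dominated by the sink measure. Letting $N\to\infty$ gives the bound on collisions, since $\int\langle v,\mathbf n\rangle_+\,d\gamma\le1$. In particular, their number is almost surely finite. The law at time $T$ is thus a probability measure dominated by $\Pi$, and so equals $\Pi$. ∎

The walk is consequently well defined from any start with a density, and $\mu_{\lambda,y}$ is stationary.

**Implementation.** Free flight for time $t$ is the map
$$(x-y,\ v)\mapsto\Big((x-y)\cos\lambda t+\tfrac{\sin\lambda t}{\lambda}v,\ \ v\cos\lambda t-\lambda(x-y)\sin\lambda t\Big).\tag{4}$$
The same formula governs each pair $(\langle a_i,x-y\rangle,\langle a_i,v\rangle)$. So the next hitting time of the $i$th hyperplane can be found in $O(1)$ operations. A collision with facet $j$ adds $c\,a_j$ to $v$, where $c=-(\langle a_j,v\rangle+\xi|a_j|)/G_{jj}$. This adds $c\,G_{ij}$ to $\langle a_i,v\rangle$.

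Tracking a set $S$ of constraints therefore costs $O(|S|)$ per collision. Tracking all of them, a step with $\mathcal N$ collisions costs $O(m^2+m\mathcal N)$.

## 4 Analysis of the walk from a cold start

### 4.1 Entropy contraction: Proof of Theorem 1.3

Rescaling space and time, assume that $\lambda=1$ and $y=0$. Write $\mu_*=\mu_{1,0}$ and $\nu'=\nu\mathcal W_{1,0}$, and put $H=D(\nu\|\mu_*)$ and $H'=D(\nu'\|\mu_*)$. The density $w$ of the duration vanishes at $0$ and $10$, and a direct calculation gives $\int (w')^2/w=2/5$.

Let $(x_t,v_t)$ start from $\nu\otimes\gamma$, and let $(X,V)$ be its state at the random final time. By Lemma 3.1 and data processing, $(x_t,v_t)$ has relative entropy at most $H$ with respect to $\Pi$. By convexity, so does $(X,V)$. The chain rule and (2) give
$$\mathbb E\,D(\mathrm{law}(V\mid X)\,\|\,\gamma)\le H-H',\qquad \mathbb E\big|\mathbb E[v_t\mid x_t]\big|^2\le2H.\tag{5}$$
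Also, $\mathbb E|v_t|^2$ is bounded uniformly in $t$, by (2).

Let $\nabla\psi$ be the Brenier map from $\nu'$ to $\mu_*$, and let $B$ be the Hessian of $\psi$, as in Theorem B.1. Put $u(x)=x-\nabla\psi(x)$ and $W^2=\mathbb E|u(X)|^2$. We claim that
$$-\int w'(t)\,\mathbb E\langle v_t,u(x_t)\rangle\,dt\le\mathbb E\big[\langle V,(I-B(X))V\rangle-\langle X,u(X)\rangle\big].\tag{6}$$

Let $\psi_\delta$ be a mollification of $\psi$. It is convex and $\nabla\psi_\delta$ takes values in $P$. Put $u_\delta(x)=x-\nabla\psi_\delta(x)$ and $h(t)=\langle v_t,u_\delta(x_t)\rangle$. Between collisions,
$$h'(t)=\langle v_t,(I-\nabla^2\psi_\delta(x_t))v_t\rangle-\langle x_t,u_\delta(x_t)\rangle.$$
At a collision, $v$ changes by a negative multiple of $\mathbf n$. Moreover $\langle\mathbf n,u_\delta(x_t)\rangle\ge0$, because $\nabla\psi_\delta(x_t)\in P$. So $h$ can only jump down, and hence $0\le\int(w'h+wh')\,dt$.

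Take expectations and let $\delta\to0$. Almost everywhere, $u_\delta\to u$ boundedly and $\nabla^2\psi_\delta\to B$. Fatou's lemma, applied to the nonnegative term $\langle V,\nabla^2\psi_\delta(X)V\rangle$, proves (6).

By Cauchy–Schwarz and (5), the left side of (6) is at least
$$-\Big(2H\int\frac{(w')^2}{w}\Big)^{1/2}W\ \ge\ -\tfrac25H-\tfrac12W^2.$$

For the right side, note that for any law $\rho$ and any $B\succ0$, the inequality $D(\rho\|N(0,B^{-1}))\ge0$ reads
$$\mathbb E_\rho\langle v,(I-B)v\rangle\le2D(\rho\|\gamma)-\log\det B.$$
The change of variables formula in Theorem B.1 gives
$$\log\det B(x)=\log\frac{d\nu'}{d\mu_*}(x)-\langle x,u(x)\rangle+\tfrac12|u(x)|^2.$$
Apply these conditionally on $X$ and use (5). The right side of (6) is then at most $2(H-H')-H'-W^2/2$. Comparing the two sides gives $3H'\le12H/5$. ∎

### 4.2 Bounding the number of collisions

**Lemma 4.1.** *Let $P$ be normalized and $D(\nu\|\mu_{\lambda,0})\le H$. A step of $\mathcal W_{\lambda,0}$ from $\nu$ has at most $44(H+n)/\lambda$ collisions in expectation.*

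*Proof.* Since $P/\sqrt2\subseteq P$, a change of variables gives $\mathbb E_\Pi\exp((\lambda^2|x|^2+|v|^2)/4)\le2^n$. By (2), at every time,
$$\mathbb E(\lambda^2|x_t|^2+|v_t|^2)\le4(H+n).$$
Between collisions, $\langle v_t,x_t\rangle$ has derivative at most $|v_t|^2$. At the $j$th collision it falls by at least the new speed $\xi_j$, because $\langle\mathbf n,x\rangle\ge1$ on $\partial P$. Summing over collisions up to time $T=10/\lambda$,
$$\mathbb E\sum_j\xi_j\le\mathbb E\Big[\langle v_0,x_0\rangle-\langle v_T,x_T\rangle+\int_0^T|v_t|^2dt\Big]\le\frac{44(H+n)}{\lambda}.$$
The variable $\xi_j$ is independent of whether the $j$th collision occurs by time $T$, and $\mathbb E\xi_j>1$. So the left side is at least the expected number of collisions. ∎

**Corollary 4.2.** *If $P$ is normalized, $G$ is known and $\lambda\le1$, then $\mu_{\lambda,0}$ can be sampled with error $\eta$ at cost $\tilde O(m^2/\lambda)$.*

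*Proof.* Start uniformly in the unit ball. By (3), the relative entropy is $\tilde O(n)$. By Theorem 1.3 and Pinsker's inequality, $L$ steps suffice. By Lemma 4.1, each costs $\tilde O(m^2+mn/\lambda)$ in expectation. ∎

### 4.3 Finding a center

The next lemma is a classical interior point computation. Its proof is in Appendix A.2.

**Lemma 4.3.** *In $\tilde O(m^{(3+\omega)/2})$ operations one can find an interior point $z_0$ such that $\sum_i s_i(x)/s_i(z_0)\le2m$ for all $x\in P$.*

**Proposition 4.4.** *With error $\eta$ and at cost $\tilde O(m^{(3+\omega)/2})$, one can find Dikin coordinates in which $P$ is balanced. In these coordinates $\mathbb E_\mu|x|^2\le9m$. Each further independent sample from $\mu$, with error $\eta$, costs $\tilde O(m^{5/2})$.*

*Proof.* For an interior point $z$, let $\Xi(z)=\max_i\bar s_i/s_i(z)$. Start from $z=z_0$, where $\Xi\le2m$, and repeat the following round. Pass to Dikin coordinates at $z$, and let $\nu=\mu_{\lambda,0}$ with $\lambda^2=1/(64m)$. Let $\hat x$ be the average of $L$ independent samples from $\nu$. Move to $z'=(z_0+\hat x)/2$. By Corollary 4.2, a round costs $\tilde O(m^\omega+m^{5/2})$.

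Every iterate has $s_i(z)\ge s_i(z_0)/2$, and so $\sum_i\bar s_i/s_i(z)\le4m$. By (1) and Lemma 2.1(1),
$$\mathbb E_\mu|x|^2\le m+2\sum_i\Big(\frac{\bar s_i}{s_i(z)}\Big)^2\le m\,(1+8\,\Xi(z)).\tag{7}$$
It follows that
$$D(\mu\|\nu)=\frac{\lambda^2}2\mathbb E_\mu|x|^2+\log\mathbb E_\mu e^{-\lambda^2|x|^2/2}\le\frac{1+8\,\Xi(z)}{128}.$$
Apply (2) to $s_i/(2\mathbb E_\nu s_i)$, with $\nu$ as the reference measure. Lemma 2.1(1) gives
$$\bar s_i\le2\,\mathbb E_\nu s_i\cdot(D(\mu\|\nu)+\log2).$$
By Lemma 2.1(3), $s_i(z')\ge\mathbb E_\nu s_i/4$ for all $i$, except with probability $2me^{-\Omega(L)}$. Hence
$$\Xi(z')\le\Xi(z)/2+6.$$
After $\lceil\log_2 2m\rceil$ rounds we have $\Xi(z)\le13$.

In Dikin coordinates at such a point, put $\rho=L\sqrt m$. By (1) and Lemma 2.1(1), $\mu(|x|>\rho)\le2me^{-L/26}$. Draw $X\sim\mu_{1/\rho,0}$ and accept it with probability $\exp((|X|^2/\rho^2-1)/2)\,\mathbf 1_{|X|\le\rho}$. Acceptance has probability at least $1/2$, and an accepted point has law $\mu$ conditioned on $|x|\le\rho$. This samples $\mu$ at cost $\tilde O(m^{5/2})$.

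Finally, take Dikin coordinates at the average of $L$ such samples. By Lemma 2.1(3), $P$ is now balanced. The first inequality in (7) gives $\mathbb E_\mu|x|^2\le9m$. ∎

## 5 Running many walks at once

In this section $P$ is balanced and $G$ is known. There are $k\le m$ walkers. Walker $l$ has a frequency $\lambda_l\ge\lambda_*$, where $\lambda_*\le1$, and a pair $(X_l,y_l)$ planted at $\lambda_l$. Different pairs may be arbitrarily dependent.

**Lemma 5.1.** *One step of $\mathcal W_{\lambda_l,y_l}$ from $X_l$, for all $l$, can be implemented with error $\eta$ at cost $\tilde O(m^2k^{(\omega-1)/2}/\lambda_*)$.*

*Proof.* Divide time into blocks of length $\tau=k^{(\omega-3)/2}$, so that $m^{-1/2}\le\tau\le1$. There are $O(1/(\lambda_*\tau))$ blocks. In each block, do the following.

1. Compute $Ax$, $Av$ and $Ay$ for all walkers by matrix multiplication.
2. For each walker, form the list $S=\{i:s_i(x)\le L\tau\}$.
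3. Simulate that walker to the end of the block, or of its step, tracking only the constraints in $S$. Record the time $t_j$ and kick $c_ja_{i_j}$ of each collision.
4. Recover $x$ and $v$ at the final time $t$. By linearity, they are the free motion (4) plus, respectively,
$$\sum_j c_j\frac{\sin\lambda(t-t_j)}{\lambda}\,a_{i_j}\qquad\text{and}\qquad\sum_j c_j\cos\lambda(t-t_j)\,a_{i_j}.$$
For all walkers together, these sums are two products with $A^{\mathsf T}$.

Apart from the collisions in item 3, a block costs $O(m^2k^{\omega-2})$.

*Correctness.* Consider the exact trajectories, continued through all blocks. By Lemma 3.1, each has $v_t\sim\gamma$ at every time. Let $Z$ be the time average of $|\langle a_i,v_t\rangle|$ over a block. Since $|a_i|\le1$, Jensen's inequality gives $\mathbb Ee^{Z^2/4}\le\sqrt2$. By a union bound, with probability $1-\eta$ no slack of any walker changes by more than $L\tau$ within any block. On this event no constraint outside $S$ is hit, so the simulation is exact.

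*Cost of the collisions.* Put $\theta=2L\tau$. On the same event, a collision at $x$ costs $O(|S|)$, and $|S|\le\#\{i:s_i(x)\le\theta\}$. The density $\mu_{\lambda,y}$ averages over $y$ to the constant $1/\operatorname{vol}P$. By Lemma 3.1, the expected cost per walker and block is therefore at most a constant times
$$\tau\sum_i\frac1{\operatorname{vol}P}\int_{\partial P}\mathbf 1_{s_i\le\theta}\,dS.$$
Let $\chi=(2-s_i/\theta)_+$. We have $\langle x,\mathbf n\rangle\ge1$ on $\partial P$ and $\langle a_i,x\rangle\le1$ on $P$. The divergence theorem and Lemma 2.1(2) give
$$\frac1{\operatorname{vol}P}\int_{\partial P}\mathbf 1_{s_i\le\theta}\,dS\le\mathbb E_\mu\operatorname{div}(\chi x)\le\Big(2n+\frac1\theta\Big)\mu(s_i\le2\theta)\le84(2n\theta+1).$$
So the collisions cost $O(L\tau^2m^2)$ per walker and block. As $k\tau^2=k^{\omega-2}$, a whole block costs $\tilde O(m^2k^{\omega-2})$. Multiplying by the number of blocks proves the lemma. ∎

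**Proposition 5.2.** *With error $\eta$ and at cost $\tilde O(m^2k^{(\omega-1)/2}/\lambda_*)$, one can generate $Y_1,\dots,Y_k$ that, conditionally on all the pairs, are independent with $Y_l\sim\mu_{\lambda_l,y_l}$.*

*Proof.* Let $\Lambda=\max_l\lambda_l$, and let $\zeta$ be a small constant times $\eta/(k(m+\Lambda))$. Start walker $l$ at a uniform point $X'_l$ of $B(X_l,\zeta)$, and take $L$ steps. The walkers use independent randomness.

By Lemma 2.1(2) and Markov's inequality, with probability $1-O(\eta)$ all these balls lie in $P$ and $\lambda_l^2|X_l-y_l|^2\le nk/\eta$ for all $l$. Condition on such pairs. By (3), each starting law has relative entropy polynomial in the parameters. By Theorem 1.3, each output is within $\eta/k$ of $\mu_{\lambda_l,y_l}$ in total variation.

For the cost, shifting the first component of a planted pair by at most $\zeta$ changes its law by at most $42m\zeta+\Lambda\zeta$ in total variation. So, except with total probability $O(\eta)$, every walker can be coupled to coincide with one started from a planted pair. Steps preserve planted pairs, and the estimates in Lemma 5.1 use only the law of each walker separately. That lemma therefore applies to all $L$ steps. Rescaling $\eta$ completes the proof. ∎

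## 6 Estimating the volume: Proof of Theorem 1.1

Use Proposition 4.4 to balance $P$, keeping track of the Jacobian. Draw $X\sim\mu$ and $g\sim\gamma$ independently. Define
$$U_\lambda(x)=\tfrac12|\lambda(x-X)-g|^2,\qquad Z_\lambda=\int_Pe^{-U_\lambda},\qquad\mu_\lambda=\frac{e^{-U_\lambda}\mathbf 1_P}{Z_\lambda}.$$
Then $\mu_\lambda=\mu_{\lambda,y}$ for $y=X+g/\lambda$, and $(X,y)$ is planted at $\lambda$.

**The estimator.** Let $c$ be a small absolute constant. Put $\lambda_0=c\epsilon/\sqrt m$, and let $J$ be the least integer with $2^J\lambda_0\ge m/(c\epsilon)$. For each $\ell=\lambda_0,2\lambda_0,\dots,2^{J-1}\lambda_0$, divide $[\ell,2\ell]$ into
$$k_\ell=\big\lceil Jm\min(1,\ell^2)/(c\epsilon^2)\big\rceil$$
equal parts. This gives a grid $\lambda_0<\dots<\lambda_K$.

Given $(X,g)$, draw independent $Y_j\sim\mu_{\lambda_j}$ for $j<K$. With $\Delta_j=U_{\lambda_{j+1}}-U_{\lambda_j}$, output $\hat v$ defined by
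$$\log\hat v=\frac{|g|^2}2+\sum_{j<K}\Delta_j(Y_j)+\frac n2\log2\pi-n\log\lambda_K.$$

Write $\mathbb E_j$ for expectation under $\mu_{\lambda_j}$, and put $D_j=D(\mu_{\lambda_j}\|\mu_{\lambda_{j+1}})$. Since $\log Z_{\lambda_j}-\log Z_{\lambda_{j+1}}=\mathbb E_j\Delta_j-D_j$, we have
$$\log\frac{\hat v}{\operatorname{vol}P}=\log F-\log p+\sum_jD_j+\sum_j\big(\Delta_j(Y_j)-\mathbb E_j\Delta_j\big),\tag{8}$$
where
$$F=\frac{e^{|g|^2/2}Z_{\lambda_0}}{\operatorname{vol}P},\qquad p=\frac{\lambda_K^nZ_{\lambda_K}}{(2\pi)^{n/2}}.$$
We show that each of the four terms in (8) is at most $\epsilon/4$ in absolute value, except with probability $O(c)$.

**The endpoints.** We have
$$F=\mathbb E_{x\sim\mu}\exp\big(\lambda_0\langle g,x-X\rangle-\lambda_0^2|x-X|^2/2\big).$$
Averaging over $g$ gives $\mathbb EF=1$, and Jensen's inequality gives $\mathbb E\log F\ge-18m\lambda_0^2$. Thus $\mathbb E(F-1-\log F)\le18c^2\epsilon^2$. Since $F-1-\log F\ge\min(1,\log^2F)/3$, Markov's inequality controls the first term.

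Next, $p$ is the conditional probability that $X+(g+g')/\lambda_K\in P$, for a fresh $g'\sim\gamma$. Lemma 2.1(2) gives $\mathbb E(1-p)\le42m/\lambda_K\le42c\epsilon$. This controls the second term.

**The bias.** Let $Y\sim\mu_\lambda$ given $(X,g)$, and put $d_\lambda=\mathbb E|Y-X|^2$. Given $y$, the points $X$ and $Y$ are independent with the same law. In particular, $(Y,y)$ is also planted. Hence
$$d_\lambda\le4\min(9m,\ n/\lambda^2),\qquad\mathbb E\langle g,Y-X\rangle=\lambda\,\mathbb E\langle y-X,Y-X\rangle=\tfrac\lambda2d_\lambda.\tag{9}$$
The last equality follows by exchanging $X$ and $Y$ and adding.

Consider $\lambda_j\in[\ell,2\ell)$. With $\delta=\ell/k_\ell$ and $\lambda'=\lambda_j+\delta/2$,
$$\Delta_j(x)=\delta\big(\lambda'|x-X|^2-\langle g,x-X\rangle\big).\tag{10}$$
The sum of $D_j$ and the reverse relative entropy equals $\mathbb E_j\Delta_j-\mathbb E_{j+1}\Delta_j$. By (9) and (10),
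$$\mathbb ED_j\le\tfrac\delta2\big(\lambda_{j+1}d_{\lambda_j}-\lambda_jd_{\lambda_{j+1}}\big)=\tfrac\delta2\big(\lambda_jd_{\lambda_j}-\lambda_{j+1}d_{\lambda_{j+1}}\big)+\tfrac{\delta^2}2\big(d_{\lambda_j}+d_{\lambda_{j+1}}\big).$$
The first part telescopes. The sum over $[\ell,2\ell)$ is therefore at most
$$\tfrac32\,\delta\ell\max_{\lambda\ge\ell}d_\lambda=O\big(m\min(1,\ell^2)/k_\ell\big)=O(c\epsilon^2/J).$$
So $\mathbb E\sum_jD_j=O(c\epsilon^2)$, which controls the third term.

**The variance.** Write $\lambda=\lambda_j$ and $Y=Y_j$, and note that $\lambda'\le2\lambda$. The measure $\mu_\lambda$ has Poincaré constant at most $\lambda^{-2}$ (Theorem B.2). By (9) and (10),
$$\mathbb E\operatorname{Var}_j\Delta_j\le\frac{\delta^2}{\lambda^2}\,\mathbb E|2\lambda'(Y-X)-g|^2=O(\delta^2n/\lambda^2).$$

For small $\lambda$ we need a second bound. The vector $g'=\lambda(y-Y)$ is a standard Gaussian independent of $Y$, and $g=g'+\lambda(Y-X)$. Thus
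$$\Delta_j(Y)/\delta=\big[\lambda'|Y-X|^2-\lambda\langle Y-X,Y\rangle\big]-\langle g',Y\rangle+\langle g,X\rangle.$$
The bracket has gradient $O(\lambda(|X|+|Y|))$ in $Y$. By the Poincaré inequality, its expected conditional variance is $O(m)$. The next term has second moment $\mathbb E|Y|^2\le9m$. The last term is constant given $(X,g)$. Hence $\mathbb E\operatorname{Var}_j\Delta_j=O(\delta^2m)$.

Together, these bounds show that $[\ell,2\ell)$ contributes $O(m\min(1,\ell^2)/k_\ell)=O(c\epsilon^2/J)$. By conditional independence, the fourth term of (8) has second moment $O(c\epsilon^2)$. For small $c$, the estimate is therefore correct with probability at least $9/10$.

**The cost.** For each $\ell$, generate the $k_\ell$ samples by Proposition 5.2, in groups of at most $m$, with $\lambda_*=\min(1,\ell)$. Note that $k_\ell=\tilde O(m\lambda_*^2/\epsilon^2)$. If $k_\ell\le m$, the cost is
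$$\tilde O\Big(m^2k_\ell^{(\omega-2)/2}\cdot\frac{\sqrt{k_\ell}}{\lambda_*}\Big)=\tilde O\big(m^{(3+\omega)/2}/\epsilon\big).$$
If $k_\ell>m$, it is
$$\tilde O\Big(\frac{k_\ell}m\cdot\frac{m^{(3+\omega)/2}}{\lambda_*}\Big)=\tilde O\big(m^{(3+\omega)/2}/\epsilon^2\big).$$
There are $J=O(\log(m/\epsilon))$ values of $\ell$. Choosing the implementation errors to sum to at most $1/10$ completes the proof. ∎

## 7 Amortized sampling and rounding: Proof of Theorem 1.2

Let $\mathcal K_\lambda$ be the proximal sampler [LST21]. From $x$, it draws $y=x+g/\lambda$ and then a point from $\mu_{\lambda,y}$. It is reversible with respect to $\mu$ and positive semidefinite. The following estimate is known (see [CCSW22]), and we include a short proof.

**Lemma 7.1.** *If the Poincaré constant of $\mu$ is at most $\lambda^{-2}$, then $\mathcal K_\lambda$ has norm at most $2/3$ on mean-zero functions in $L^2(\mu)$.*

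*Proof.* For a planted pair and a mean-zero $f$, let $h(y)=\mathbb E[f(X)\mid y]$. Then $\nabla h=\lambda^2\operatorname{Cov}(f(X),X\mid y)$. Since $\operatorname{Cov}(X\mid y)\preceq\lambda^{-2}I$, we get $|\nabla h|^2\le\lambda^2\operatorname{Var}(f(X)\mid y)$. The law of $y$ has Poincaré constant at most $2\lambda^{-2}$, so
$$\operatorname{Var}h\le2(\operatorname{Var}f-\operatorname{Var}h).$$
Finally, $\langle f,\mathcal K_\lambda f\rangle=\operatorname{Var}h$. ∎

Work in the coordinates of Proposition 4.4, and put $M=\mathbb E_\mu xx^{\mathsf T}$. For $\kappa\ge1$, call a matrix $N\succ0$ *$\kappa$-good* if
$$a_i^{\mathsf T}Na_i\le4L^2\ \text{ for all }i,\qquad M\preceq\kappa N.$$
The identity is $9m$-good.

**Sampling with a good matrix.** Write $N=\Gamma\Gamma^{\mathsf T}$ and apply the map $x\mapsto2L\,\Gamma^{-1}x$. The slacks are unchanged and the new normals have length at most one, so $P$ stays balanced. The covariance is now at most $4L^2\kappa I$. By Theorem B.2, Lemma 7.1 applies with some $\lambda\le1$ satisfying $1/\lambda=\tilde O(\sqrt\kappa)$.

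Draw a fresh $X\sim\mu$, independent of $N$. Run $k\le m$ conditionally independent copies of $\mathcal K_\lambda$ from $X$, for $L$ steps each, and map the results back. Every copy has law $\mu$ at all times, so Proposition 5.2 applies at each step. The cost is
$$\tilde O\big(m^{5/2}+m^\omega+m^2k^{(\omega-1)/2}\sqrt\kappa\big).\tag{11}$$
The outputs $Y_l$ are uniform, and are i.i.d. given $X$. For bounded $f$, Lemma 7.1 gives
$$\mathbb E\,\big|\mathbb E[f(Y_l)\mid X]-\mathbb E_\mu f\big|\le(2/3)^L\|f\|_\infty.\tag{12}$$

**Improving the matrix.** Let $\hat M=\frac1k\sum_lY_lY_l^{\mathsf T}$ and $\theta=mL^3/k$. We claim that $I+\hat M$ is $(2+\theta)$-good, except with probability $\mathrm{poly}(m)e^{-\Omega(L)}$.

By Lemma 2.1(1), $|\langle a_i,Y_l\rangle|\le L$ for all $i,l$, outside an event of this size. This gives the first condition.

For the second, put $Y'_l=Y_l\mathbf 1_{|Y_l|^2\le mL^2}$ and $M_X=\mathbb E[Y'_lY_l'^{\mathsf T}\mid X]$. By (1) and Lemma 2.1(1), truncation changes $M$ by at most $1/2$ in norm. Applying (12) entrywise then shows that $M\preceq M_X+I$, outside an event of the stated size.

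Now condition on $X$ and put $T=(M_X+\theta I)^{-1/2}$. The independent matrices $TY'_lY_l'^{\mathsf T}T/k$ have norm at most $1/L$. Split the fixed matrix $\theta T^2$ into equal pieces of norm at most $1/L$. The expectations of all these matrices sum to $I$, so Theorem B.3 gives $\hat M+\theta I\succeq(M_X+\theta I)/2$, again outside such an event. Hence
$$M\preceq2\hat M+(1+\theta)I\preceq(2+\theta)(I+\hat M),$$
which proves the claim.

**Conclusion.** Perform this improvement for $k=1,2,4,\dots$, as long as $k\le m$. The stage with $k$ samples uses $\kappa=\tilde O(m/k)$. By (11), it costs $\tilde O(m^{(3+\omega)/2})$. At the end, $\kappa=\tilde O(1)$.

Any number of samples can now be generated from a common fresh $X$, in groups of $m$, at cost $\tilde O(m^{(3+\omega)/2})$ per group. Given $X$, the point $Y_l$ is independent of the others. So (12) with $f=\mathbf 1_E$ proves the first part of the theorem.

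For the second part, let $\bar x$ and $\Sigma$ be the mean and covariance of $\mu$. The vector $\tilde Y_l=(1,\Sigma^{-1/2}(Y_l-\bar x))$ has second moment matrix $I$. Its coordinates have exponential tails, so $|\tilde Y_l|^2\le(n+1)L^2$ except with probability $ne^{-\Omega(L)}$. Truncate at this level. As above, (12) shows that the conditional second moment matrix is within $1/100$ of $I$, except with probability $\mathrm{poly}(m)e^{-\Omega(L)}$. With $O(nL^3)$ samples, Theorem B.3 then puts the empirical second moment matrix within $1/10$ of $I$. The empirical mean and covariance of the $Y_l$ therefore define the required affine map. They can be computed in $\tilde O(n^\omega)$ operations. ∎

# Appendix

## A Proofs omitted from main text

### A.1 Proof of Lemma 2.1(2)

Let $f$ be the density, and suppose that $f(u_0)=h>0$ for some $u_0\le\bar S/2$. Since $\int f=1$, the density is at most $h/e$ somewhere in $(u_0,u_0+e/h]$. Log-concavity gives $f(u_0+t)\le he^{-th/e}$ for $t\ge e/h$. Thus $\bar S\le u_0+(e+e^2)/h$, and so $h\le21/\bar S$. This proves the bound for $u\le\bar S/2$. For larger $u$ it is trivial. ∎

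### A.2 Proof of Lemma 4.3

We use path following [Ren88] with lazy updates [Kar84, Vai89]. Let $\phi=-\sum_i\log s_i$ and $H_x=\nabla^2\phi(x)$. Let $\|\cdot\|_x$ be the norm defined by $H_x$, with dual $\|\cdot\|_x^*$. For all $q\in\mathbb R^m$,
$$\Big\|\sum_iq_ia_i/s_i(x)\Big\|_x^*\le|q|.$$
In particular, $\|\nabla\phi(x)\|_x^*\le\sqrt m$.

Put $g_0=\nabla\phi(x_{\rm in})$ and $e=\nabla\phi(x)-\theta g_0$. Start from $x=x_{\rm in}$ and $\theta=1$, and maintain $\|e\|_x^*\le1/20$. Also maintain numbers $u_i$ with $|\log(u_i/s_i(x))|\le1/50$, and the inverse of $\tilde H=\sum_ia_ia_i^{\mathsf T}/u_i^2$.

In each iteration, multiply $\theta$ by $1-1/(40\sqrt m)$. After this, $\|e\|_x^*\le1/10$. Move by $h=-\tilde H^{-1}e$, and put $d_i=\langle a_i,h\rangle/s_i(x)$, so that $|d|=\|h\|_x\le0.105$. The new residual is
$$(e+H_xh)+\sum_i\frac{a_i}{s_i(x)}\frac{d_i^2}{1-d_i}.$$
Its dual norm at $x$ is at most $0.0041+0.0124$. Passing to the norm at $x+h$ costs a factor of at most $1+|d|$, so the invariant is restored.

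If $\|v\|_x\le1$, then $x\pm v\in P$, and so $|v|\le R$. Since $|g_0|\le m/r$, we have $\|g_0\|_x^*\le mR/r$. Therefore $\|\nabla\phi(x)\|_x^*\le1/10$ after $J=O(\sqrt m\log(mR/r))$ iterations. Let $z_0$ be the final point. For $x'\in P$ and $\xi_i=s_i(x')/s_i(z_0)\ge0$,
$$\sum_i(\xi_i-1)=-\langle\nabla\phi(z_0),x'-z_0\rangle\le\tfrac1{10}|\xi-\mathbf 1|\le\tfrac1{10}\Big(m+\sum_i\xi_i\Big).$$
Thus $\sum_i\xi_i\le2m$.

Reset $u_i$ to $s_i(x)$ only when its invariant fails. An iteration changes the vector $(\log s_i)_i$ by at most $\sqrt m$ in $\ell_1$ norm, so there are $O(J\sqrt m)$ resets in all. By the Woodbury formula, an iteration with $k$ resets costs $O(m^2(1+k)^{\omega-2})$. By concavity, the total is $O(Jm^2m^{(\omega-2)/2})=\tilde O(m^{(3+\omega)/2})$. ∎

## B Some results used in proofs

**Theorem B.1 ([Bre91, McC97]).** *Let $\nu,\rho$ be probability densities on a convex body $P$. There is a convex function $\psi:\mathbb R^n\to\mathbb R$, with all subgradients in $P$, whose gradient pushes $\nu$ forward to $\rho$. Let $B$ be the density of the absolutely continuous part of its distributional Hessian. For $\nu$-almost every $x$, we have $B(x)\succ0$ and $\nu(x)=\rho(\nabla\psi(x))\det B(x)$.*

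The Poincaré constant of a measure $\rho$ is the least $C_P$ such that $\operatorname{Var}_\rho f\le C_P\,\mathbb E_\rho|\nabla f|^2$ for all smooth $f$.

**Theorem B.2 ([BL76], [Kla23]).** *The Poincaré constant of $\mu_{\lambda,y}$ is at most $\lambda^{-2}$. That of $\mu$ is $O(\log(n+1))\,\|\operatorname{Cov}\mu\|$.*

The logarithm has since been removed (see [BKL26]), but we do not need this. The second assertion is used only for Theorem 1.2.

**Theorem B.3 ([Tro12]).** *Let $W_j$ be independent positive semidefinite $d\times d$ matrices with $\|W_j\|\le1/L$ and $\sum_j\mathbb EW_j=I$. For $\delta\in(0,1)$,*
$$\Pr\Big[\big\|\textstyle\sum_jW_j-I\big\|>\delta\Big]\le2de^{-\delta^2L/3}.$$

## References

- [ADV+25] J. Alman, R. Duan, V. Vassilevska Williams, Y. Xu, Z. Xu, R. Zhou. More asymmetry yields faster matrix multiplication. SODA 2025.
- [BH74] J. Bunch, J. Hopcroft. Triangular factorization and inversion by fast matrix multiplication. *Math. Comp.*, 1974.
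- [BKL26] P. Bizeul, B. Klartag, J. Lehec. Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474.
- [BL76] H. Brascamp, E. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.*, 1976.
- [Bre91] Y. Brenier. Polar factorization and monotone rearrangement of vector-valued functions. *Comm. Pure Appl. Math.*, 1991.
- [CCSW22] Y. Chen, S. Chewi, A. Salim, A. Wibisono. Improved analysis for a proximal algorithm for sampling. COLT 2022.
- [CFTZ21] A. Chalkis, V. Fisikopoulos, E. Tsigaridas, H. Zafeiropoulos. Geometric algorithms for sampling the flux space of metabolic networks. SoCG 2021.
- [CV18] B. Cousins, S. Vempala. Gaussian cooling and $O^*(n^3)$ algorithms for volume and Gaussian volume. *SIAM J. Comput.*, 2018.
- [DFK91] M. Dyer, A. Frieze, R. Kannan. A random polynomial-time algorithm for approximating the volume of convex bodies. *J. ACM*, 1991.
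- [EL26] A. Eberle, F. Lörler. Space-time divergence lemmas and optimal non-reversible lifts of diffusions on Riemannian manifolds with boundary. 2026.
- [Eld13] R. Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. *Geom. Funct. Anal.*, 2013.
- [GP14] E. Gryazina, B. Polyak. Random sampling: billiard walk algorithm. *European J. Oper. Res.*, 2014.
- [GSTY26] A. Gu, B. Shi, K. Tian, H. Yang. Polytope sampling at the speed of isoperimetry. arXiv:2610.23775.
- [JLLV26] H. Jia, A. Laddha, Y. T. Lee, S. Vempala. Reducing isotropy and volume to KLS: faster rounding and volume algorithms. 2026. Conference version in STOC 2021.
- [Kar84] N. Karmarkar. A new polynomial-time algorithm for linear programming. *Combinatorica*, 1984.
- [Kla23] B. Klartag. Logarithmic bounds for isoperimetry and slices of convex sets. *Ars Inveniendi Analytica*, 2023.
- [KPB61] S. Karlin, F. Proschan, R. Barlow. Moment inequalities of Pólya frequency functions. *Pacific J. Math.*, 1961.
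- [KV26] Y. Kook, S. Vempala. Spectral gaps of hit-and-run and coordinate hit-and-run. arXiv:2608.16878.
- [LPST26] Y. P. Liu, R. Peng, A. Stepin, C. Tang. Near-optimal oracle bounds for isotropic rounding. arXiv:2610.06706.
- [LST21] Y. T. Lee, R. Shen, K. Tian. Structured logconcave sampling with a restricted Gaussian oracle. COLT 2021.
- [Lu26] J. Lu. A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics. Preprint, 2026.
- [LV18] Y. T. Lee, S. Vempala. Convergence rate of Riemannian Hamiltonian Monte Carlo and faster polytope volume computation. STOC 2018.
- [McC97] R. McCann. A convexity principle for interacting gases. *Adv. Math.*, 1997.
- [MV19] O. Mangoubi, N. Vishnoi. Faster polytope rounding, sampling, and volume computation via a sub-linear ball walk. FOCS 2019.
- [MW26] P. Monmarché, L. Wang. On the entropic convergence for piecewise deterministic samplers: speedup and obstruction. Preprint, 2026.
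- [NRS22] H. Narayanan, A. Rajaraman, P. Srivastava. Sampling from convex sets with a cold start using multiscale decompositions. arXiv:2211.04439.
- [PP14] A. Pakman, L. Paninski. Exact Hamiltonian Monte Carlo for truncated multivariate Gaussians. *J. Comput. Graph. Statist.*, 2014.
- [Ren88] J. Renegar. A polynomial-time algorithm, based on Newton's method, for linear programming. *Math. Program.*, 1988.
- [RV08] L. Rademacher, S. Vempala. Dispersion of mass and the complexity of randomized geometric algorithms. *Adv. Math.*, 2008.
- [Tro12] J. Tropp. User-friendly tail bounds for sums of random matrices. *Found. Comput. Math.*, 2012.
- [Vai89] P. Vaidya. Speeding-up linear programming using fast matrix multiplication. FOCS 1989.
- [Ver67] L. Verlet. Computer "experiments" on classical fluids. I. *Phys. Rev.*, 1967.
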